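# The Cabling Conjecture for knots of tunnel number at least four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any counterexample to the Cabling Conjecture has tunnel number 2 or 3. In particular, every reducible surgery on a non-trivial knot in $S^3$ whose Heegaard genus is not 3 or 4 is a cabling surgery.

## 1. Introduction

Surgery on a cable knot along the slope of its cabling annulus gives a reducible manifold. (Torus knots count as cables.) The Cabling Conjecture of González-Acuña and Short [GS] says that no other surgery on a non-trivial knot in $S^3$ is reducible.

**Previous results.** A reducible surgery has non-zero integral slope [Ga, GL1] and a lens space summand [GL2]. The conjecture is known for:

- torus knots [Mo] and satellite knots [Sc];
- alternating knots [MT], arborescent knots [Wu] and genus one knots [BZ];
- symmetric knots [EM, HS], which include all knots of tunnel number one;
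- knots of bridge number at most 5 [Ho1, Gv];
- knots of bridge number at least 6 and bridge distance at least 3, by Blair, Campisi, Johnson, Taylor and Tomova [BCJTT];
- surgeries that are connected sums of lens spaces, by Greene [Gr].

The authors of [BCJTT] proposed to finish the problem by treating the knots of bridge distance at most 2. To my knowledge, no upper bound was known for the tunnel number of a counterexample or for the Heegaard genus of its surgery. We prove such bounds, with no assumption on distance, bridge number or symmetry. Write $t(K)$ for tunnel number and $g(M)$ for Heegaard genus.

**Theorem 1.** *Let $K\subset S^3$ be a non-trivial knot with a reducible surgery that is not a cabling surgery. Then $t(K)$ is $2$ or $3$. In particular, the Cabling Conjecture holds for every knot of tunnel number at least $4$.*

**Corollary 2.** *Let $M$ be a reducible surgery on a non-trivial knot $K\subset S^3$.*

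1. *If $g(M)\notin\{3,4\}$, then the surgery is a cabling surgery.*
2. *If the Alexander module of $K$, or the first homology of its double branched cover, needs more than three generators, then the surgery is a cabling surgery.*
3. *If $M$ has more than two prime summands, then $t(K)=3$, and $M$ is the sum of two lens spaces and a homology sphere of Heegaard genus two.*

In (3), it was known that $M$ is the sum of two lens spaces and some homology sphere [VS, Hw]. I do not prove the full conjecture: tunnel numbers 2 and 3 remain open.

**Method.** Gordon and Luecke find a configuration, called a great web, in the intersection of a reducing sphere with a level sphere. By a theorem of Hoffman, the web contains many spanning trees. We observe that one of these trees consists of at most three families of parallel arcs on the reducing sphere. This gives a submanifold $N$ of the knot exterior with at most three tunnels (§4). If its complement consists of handlebodies, we are done. Otherwise two maximum principles (§5) reduce the problem to a single genus two surface, which we eliminate with theorems of Gabai and Scharlemann (§6).

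The ghost count in Lemma 4 is due to Gordon and Luecke, and the graph $\Gamma$ and its edge count come from Zufelt [Z]. Zufelt also remarks, without proof, that the edges along the boundary of a web can be described. Lemma 5 is a statement of this kind; similar labellings appear in [BF]. The extremal argument in Lemma 8 is modelled on the use of orders in one-relator group theory [DH, LW].

## 2. Setting and quoted results

We work in the PL category. A ball counts as a handlebody, and $\natural$ denotes boundary connected sum.

From now on $K$ and the slope $r$ form a counterexample to the conjecture. By the results above, $K$ is hyperbolic and $r$ is a non-zero integer. Let $X$ be the exterior of $K$. For a submanifold $X'\subset X$ containing $\partial X$, let $X'(r)$ be its union with the filling solid torus. Put $M=X(r)$, and let $K^*$ be the core of the filling torus.

Choose an essential sphere $\widehat P\subset M$ meeting the filling torus in the least possible number $m$ of meridian disks. Then $P=\widehat P\cap X$ is incompressible, hence $\pi_1$-injective in $X$. Since $H_1(M)$ is finite, $\widehat P$ separates and $m$ is even. Since $X$ is hyperbolic, $m\ge4$.

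We use the following two theorems.

**(G)** (Gabai [Ga, Corollary 8.3].) Zero surgery on a non-trivial knot in $S^3$ is irreducible.

**(S)** (Scharlemann [Sc, Theorem 6.1].) Let $W\subset S^3$ be a compact connected 3-manifold with compressible boundary. Let $k\subset W$ be a knot whose exterior in $W$ is irreducible and boundary-irreducible. If a non-trivial surgery on $k$ in $W$ is reducible, then $k$ is cabled.

**Lemma 3.**

*(a) Let $S$ be a closed connected incompressible surface of positive genus in the interior of $X$, and let $X'$ be the side of $S$ containing $\partial X$. Then $X'(r)$ is irreducible.*

*(b) The surface $P$ cuts $X$ into two handlebodies.*

*(c) A simple closed curve on $P$ that bounds no disk in $P$ is a non-trivial knot in $S^3$.*

*Proof.* (a) The manifold $X'$ is irreducible and boundary-irreducible. The surface $S$ compresses in $S^3$, and can do so only on the side containing $K$. Since $K$ is not cabled, (S) gives the claim.

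(b) Each side of $P$ is irreducible and has connected boundary. If one side is not a handlebody, maximally compressing its boundary produces a closed incompressible surface $S$ of positive genus in it. As $P$ is incompressible, $S$ is incompressible in $X$. The side $X'$ of $S$ containing $\partial X$ also contains $P$. So $X'(r)$ is reducible, contrary to (a).

(c) Push the curve $c$ off $P$. It is non-trivial in $\pi_1X$, so the link $K\cup c$ is not split. The link exterior is therefore irreducible and boundary-irreducible. Surgery on $K$ in the exterior of $c$ contains $\widehat P$, so it is reducible. If $c$ were unknotted, (S) would show that $K$ is cabled. ∎

### Graphs of intersection

By thin position [Ga], there is a sphere $\widehat Q\subset S^3$ for which $Q=\widehat Q\cap X$ has meridional boundary, is transverse to $P$, and satisfies:

- each component of $\partial Q$ meets each component of $\partial P$ once;
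- no arc of $P\cap Q$ is boundary-parallel in $P$ or in $Q$.

Label the components of $\partial P$ by $1,\dots,m$ in their order on $\partial X$. The *sign* of a label is the sign of the corresponding point of $K^*\cap\widehat P$.

The graph $G_Q\subset\widehat Q$ has the disks of $\widehat Q\setminus\operatorname{int}Q$ as vertices and the arcs of $P\cap Q$ as edges. Each edge endpoint carries a label, and the $m$ labels occur once each, in cyclic order, around every vertex. Two vertices are *parallel* if their labels run in the same direction. The *parity rule* says that an edge joining parallel vertices has labels of opposite signs at its two ends.

An *$x$-cycle* is a directed cycle on parallel vertices in which every edge has label $x$ at its tail. It is *great* if it bounds a disk in which all vertices are parallel. It is a *Scharlemann cycle* if it bounds a face.

We quote three facts. They are collected, in this setting, in [Z, §2] and [Gv, §3].

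**(W1)** (Gordon–Luecke [GL2]; see [Go, Theorem 6.1].) There is a *great web*. That is, some disk $\Delta\subset\widehat Q$ contains a non-empty set $V$ of parallel vertices, meets no other vertex, and has the following property: at most $m-2$ edge endpoints at $V$ belong to edges not contained in $\Delta$. These endpoints are called *ghosts*.

**(W2)** (Hoffman [Ho1, Ho2].) Since $m$ is minimal and $m>2$, every great $x$-cycle in $G_Q$ is a Scharlemann cycle.

**(W3)** (Gordon–Luecke [GL3].) All Scharlemann cycles of $G_Q$ have the same pair of labels. We take this pair to be $\{1,2\}$.

## 3. The web

Let $\Lambda$ be the graph formed by $V$ and all edges contained in $\Delta$, and put $v=|V|$. We may assume that $\Lambda\subset\operatorname{int}\Delta$. The *outer* face of $\Lambda$, or of a subgraph of $\Lambda$, is the face containing $\partial\Delta$. The other faces are *inner*. Every ghost lies on the outer face.

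The edges of $\Lambda$ are also arcs in $P$. There they form a second graph $\Gamma\subset\widehat P$, whose vertices are the $m$ disks of $\widehat P\setminus\operatorname{int}P$. We identify these vertices with their labels. By the parity rule, $\Gamma$ is bipartite. It need not be connected.

Call a label *regular* if it is not $1$ or $2$. Call a component of $\Gamma$ *regular* if all its vertices are regular.

**Lemma 4.**

*(a) Each regular label $x$ occurs at exactly one ghost, at a vertex $\rho_x\in V$. The edges of $\Lambda$ with an end labelled $x$, directed away from that end, form a spanning tree $T_x$ of $\Lambda$ directed towards $\rho_x$.*

*(b) We have $v\ge2$, and the vertices $1$ and $2$ are adjacent in $\Gamma$.*

*(c) Every component of $\Gamma$ has equally many positive and negative vertices.*

*Proof.* Start at any vertex of $V$ and repeatedly leave by the endpoint labelled $x$. No edge of $\Lambda$ has label $x$ at both ends, so we reach either a ghost or a great $x$-cycle. If $x$ is regular, (W2) and (W3) exclude the cycle. Thus each of the $m-2$ regular labels has a ghost. By (W1) it has exactly one, and there are no other ghosts. This proves (a).

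For $x=1$ the same walk ends in a Scharlemann cycle. This cycle has at least two vertices, because no arc is boundary-parallel in $Q$. Its edges have labels $1$ and $2$. This proves (b).

In $\Gamma$, every regular vertex has valence $v-1$. The vertices $1$ and $2$ have valence $v$, have opposite signs, and lie in the same component. Counting the edges of a component at their positive ends and at their negative ends gives (c). ∎

Let $\Gamma_0$ be a regular component of $\Gamma$. Let $\Lambda_0\subset\Lambda$ consist of all of $V$ and the edges of $\Gamma_0$. It is connected, since it contains a tree $T_x$. The labels of $\Gamma_0$ inherit a cyclic order from $K^*$.

**Lemma 5.** *Every edge on the outer face of $\Lambda_0$ joins two labels that are consecutive among the labels of $\Gamma_0$.*

*Proof.* Ignore all other labels, and renumber those of $\Gamma_0$ by $\mathbb Z/n$ in cyclic order. Traverse the boundary of each face of $\Lambda_0$ so that labels increase along its corners. Because the vertices are parallel, this is possible, and the two sides of an edge are traversed in opposite directions.

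Give each corner the length $\lambda$ by which the label increases along it. Thus $\lambda$ is $1$ plus the number of ghosts in the corner. Give an edge side traversed from label $y$ to label $y'$ the length $\ell\in\{1,\dots,n-1\}$ congruent to $y-y'$. For each face $f$,
$$d_f=\frac1n\Big(\sum_{\text{sides of }f}\ell-\sum_{\text{corners of }f}\lambda\Big)$$
is an integer. The two sides of an edge have total length $n$, and so do the corners at a vertex. Euler's formula gives
$$\sum_f d_f=\#\text{edges}-v=\#\text{faces}-2.$$

On an inner face every $\lambda$ is $1$, so $d_f\ge0$. Equality would force every $\ell$ to be $1$. Then every edge of the face would be traversed starting from the same label $y$, giving a directed closed walk in $T_y$. Hence $d_f\ge1$ for every inner face, and so $d_f\le-1$ for the outer face.

The outer face contains all $n$ ghosts, so there $nd_f=\sum(\ell-1)-n$. Therefore $\ell=1$ on all its sides. ∎

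## 4. Three tunnels

The inner faces of $\Lambda$ are disks. Since $P$ is incompressible and $X$ is irreducible, we can isotope $P$ to remove all circles of intersection from these faces without changing any arc. Define
$$Z=\partial X\ \cup\ (\text{edges of }\Lambda)\ \cup\ (\text{inner faces of }\Lambda)\ \cup\ (\text{disk faces of }\Gamma).$$
Let $N$ be a regular neighbourhood of $Z$ in $X$, taken in a triangulation in which $P$ is also a subcomplex. The part of $P$ outside $N$ consists of the non-disk faces of $\Gamma$, slightly shrunk.

**Proposition 6.** *Attach handlebodies to all components of $\partial N\setminus\partial X$ in any way. The result is the union of a handlebody and a collar of $\partial X$ with at most three 1-handles attached. In particular, if the result is homeomorphic to $X$, then $t(K)\le3$.*

*Proof.* Group the edges of $\Gamma$ into maximal families joined by bigon faces. A family cannot close up cyclically, since $P$ is not an annulus. Keep one edge from each family, and let $q$ be the number of edges kept.

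The resulting graph is bipartite, and all its disk faces have at least four sides. So it has at most $q/2$ disk faces, and
$$2-m=\chi(P)=\sum_f\chi(f)-q\le-q/2 .$$
Thus $2q\le4(m-2)$. The vertices $1$ and $2$ have positive valence, so some regular vertex $x$ has valence at most $3$. In other words, the edges of $T_x$ form at most three families.

Let $Z_0\subset Z$ be the union of $\partial X$, the edges and inner faces of $\Lambda$, and the bigon faces of $\Gamma$ incident to $x$. All edges of these bigons lie in $T_x$.

The edges of $\Lambda$ not in $T_x$ are dual to a spanning tree of the dual graph of $\Lambda$. Root this dual tree at the outer face. Working away from the root, collapse each inner face from the edge that leads to its parent. This removes all inner faces of $\Lambda$ and all edges not in $T_x$. Then collapse each family at $x$, with its bigons, to a single edge.

We have collapsed $Z_0$ to the union of $\partial X$ and at most three arcs. A regular neighbourhood of $Z_0$ is therefore a collar with at most three 1-handles. The remaining faces of $Z$ add 2-handles, giving $N$. Viewed from the other side, these 2-handles are 1-handles on the attached handlebodies, and together they form a handlebody. ∎

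## 5. Two maximum principles

Put
$$\pi=\pi_1(Z/\partial X)=\pi_1(N(r))/\langle\!\langle K^*\rangle\!\rangle .$$
Each directed edge $e$ of $\Lambda$ defines an element $[e]\in\pi$, represented by closing up $e$ with any path in the filling torus. These elements generate $\pi$.

Closed edge paths of $\Lambda$ are trivial in $\pi$. So there is a function $\varphi\colon V\to\pi$ with $[e]=\varphi(u)^{-1}\varphi(u')$ for every edge $e$ from $u$ to $u'$. In particular, the edges of any one tree $T_x$ generate $\pi$.

Let $\Gamma_0$ be a regular component of $\Gamma$. Let $G$ be a quotient of $\pi$ in which the closed edge paths of $\Gamma_0$ are also trivial. Then there is a function $\theta$ from the vertices of $\Gamma_0$ to $G$ such that
$$[e]=\varphi(u)^{-1}\varphi(u')=\theta(y)^{-1}\theta(y')\quad\text{in }G \tag{1}$$
whenever an edge $e$ of $\Gamma_0$ runs from label $y$ at $u$ to label $y'$ at $u'$.

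**Lemma 7.** *Every component $F$ of $\widehat P\cap N(r)$ has zero algebraic intersection with every loop in $N(r)$. Hence $F\cap\Sigma$ is null-homologous in $\Sigma$, for each component $\Sigma$ of $\partial N(r)$.*

*Proof.* The components $F$ correspond to the components of $\Gamma$. Their intersection homomorphisms sum to zero, because $\widehat P$ separates $M$. Only one component of $\Gamma$ is not regular, so we may assume that $F$ corresponds to a regular component $\Gamma_0$.

Let $\omega$ be algebraic intersection with $F$. By Lemma 4(c), $\omega(K^*)=0$, so $\omega$ is defined on $\pi$. It vanishes on closed edge paths of $\Gamma_0$, since these can be pushed off the two-sided surface $F$. So (1) holds, written additively, with integer-valued $\varphi$ and $\theta$.

Let $e$ be an edge on the outer face of $\Lambda_0$. By Lemma 5, its two labels are joined by an arc of $K^*$ whose interior misses $F$. The labels have opposite signs, so this arc meets $F$ from the same side at both ends. The loop formed by $e$ and this arc can be pushed off $F$, so $\omega[e]=0$.

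It follows that $\varphi$ is constant on the vertices of the outer face. We may take this constant to be $0$. Then $\varphi(\rho_x)=0$ for every label $x$ of $\Gamma_0$.

Choose $x$ with $\theta(x)$ minimal. By (1), $\varphi$ does not decrease along the directed edges of $T_x$, so $\varphi\le0$ everywhere. Choosing $x$ with $\theta(x)$ maximal gives $\varphi\ge0$. Hence $\varphi=0$, and so $\omega=0$. ∎

**Lemma 8.** *A group $G$ as in (1) has no finite presentation with $s$ generators and at most $s-2$ relators.*

*Proof.* Suppose that it has one.

*Coefficients.* We use the rational derived series [Ha]: $G^{(0)}=G$, and $G^{(j+1)}$ is the kernel of $G^{(j)}\to H_1(G^{(j)};\mathbb Q)$. There are finitely many elements $\theta(y)^{-1}\theta(y')$. So we can choose $j\ge1$ such that each of them that lies in $G^{(j)}$ also lies in $G^{(j+1)}$.

Put $A=G/G^{(j)}$ and $R=\mathbb Q[A]$, and write $\bar g$ for the image in $A$ of $g\in G$. The group $A$ is non-trivial, since $H_1(G;\mathbb Q)\neq0$. It has a finite normal series with torsion-free abelian quotients. Hence $A$ has a right-invariant total order, and $R$ is a right Ore domain [COT, Proposition 2.5]. In particular, a system of equations $\sum_i a_i d_i=0$ over $R$, with fewer equations than unknowns $d_i$, has a non-zero solution in $R$.

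*An extreme label.* Form a connected graph $\overline\Gamma$ from $\Gamma_0$ by identifying labels with the same value of $\bar\theta$. Regard its vertices as elements of $A$. For every label $x$ of $\Gamma_0$, the edges of $T_x$ generate $A$, so at least one of them is not a loop in $\overline\Gamma$.

Ignore loops, and let $B$ be an end block of $\overline\Gamma$. Thus $B$ has at least two vertices, remains connected when any one vertex is removed, and contains at most one cut vertex of $\overline\Gamma$. After reversing the order on $A$ if necessary, the largest vertex $\alpha$ of $B$ is not a cut vertex. So every non-loop edge at $\alpha$ ends in the connected graph $B-\alpha$, whose vertices are all smaller than $\alpha$.

Fix a label $x$ with $\bar\theta(x)=\alpha$. For $z\in V\setminus\{\rho_x\}$, let $e_z$ be the edge of $T_x$ leaving $z$. Let $e_*$ be one of these edges that is not a loop in $\overline\Gamma$.

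*A derivation.* A derivation is a map $\delta\colon G\to R$ with $\delta(gh)=\delta(g)+\bar g\,\delta(h)$. Derivations correspond to choices of values on the $s$ generators that satisfy one linear equation for each relator. The condition $\delta[e_*]=0$ is one more linear equation. So there is a non-zero derivation with $\delta[e_*]=0$. We show that this is impossible.

On $G^{(j)}$ the map $\delta$ is a homomorphism to a rational vector space, so it vanishes on $G^{(j+1)}$. By the choice of $j$, the value $\delta\theta(y)$ therefore depends only on $\bar\theta(y)$. For an edge $e$ as in (1), put
$$\xi(e)=\delta\theta(y')-\delta\theta(y),\qquad w_e=\bar\theta(y)\bar\varphi(u)^{-1}=\bar\theta(y')\bar\varphi(u')^{-1}.$$
Then $\xi$ is the coboundary of a function on the vertices of $\overline\Gamma$. Equation (1) gives
$$\xi(e)=\bar\theta(y)\,\delta[e]=w_e\big(\delta\varphi(u')-\delta\varphi(u)\big). \tag{2}$$

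The elements $[e_z]$ generate $G$, so not all $\xi(e_z)$ vanish. Let $a\in A$ be the largest element in the union of their supports.

*Comparison.* For $z\in V$ put $h_z=\alpha\,\bar\varphi(z)^{-1}$. If $e_z$ ends at label $y'$ at the vertex $z'$, then $\bar\theta(y')\le\alpha$, and so
$$h_z=w_{e_z}=\bar\theta(y')\bar\varphi(z')^{-1}\le h_{z'} .$$
Thus $h$ does not decrease along $T_x$.

Let $e$ be an edge of $B-\alpha$, running from $u$ to $u'$ in $\Lambda$. Then $w_e<h_u$ and $w_e<h_{u'}$. Summing (2) along the paths in $T_x$ from $u$ and from $u'$ to $\rho_x$ gives
$$\xi(e)=\sum_z\pm\,w_eh_z^{-1}\,\xi(e_z),$$
where $z$ runs over the vertices of these two paths other than $\rho_x$. In every term $w_eh_z^{-1}<1$. By right-invariance, $w_eh_z^{-1}b<b$ for all $b\in A$. Hence $a$ is not in the support of $\xi(e)$.

If $e_z$ is a loop in $\overline\Gamma$, then $\xi(e_z)=0$. Otherwise $\xi(e_z)=\xi(e_z)-\xi(e_*)$ is the sum of $\xi$ along a path in $B-\alpha$. In neither case is $a$ in the support of $\xi(e_z)$. This contradicts the choice of $a$. ∎

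**Proposition 9.** *If $\Gamma$ is disconnected, then at most one component of $\partial N$ has genus greater than one, and such a component has genus two.*

*Proof.* The components and the non-disk faces of $\Gamma$ are the vertices of a tree, with edges given by adjacency on $\widehat P$. The leaves of this tree are components of $\Gamma$, and there are at least two leaves. So some leaf $\Gamma_0$ is regular.

All complementary regions of $\Gamma_0$ except one are disk faces of $\Gamma$. Their union with $\Gamma_0$ is simply connected. Hence the closed edge paths of $\Gamma_0$ are trivial in $\pi$, and Lemma 8 applies to every quotient of $\pi$.

Form $N^+$ from $N$ by restoring the neighbourhood of $K$, and filling all other sphere and torus boundary components with balls and solid tori. Let $g_i\ge2$ be the genera of the remaining boundary components. Suppose that $\sum(g_i-1)\ge2$.

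Then $N^+$ collapses to a 2-complex. So $\pi_1N^+$ has a presentation in which the generators outnumber the relators by
$$1-\chi(N^+)=1+\sum(g_i-1)\ge3 .$$
Killing $K$ adds one relator and gives a quotient of $\pi$. This contradicts Lemma 8. ∎

## 6. Proof of the theorem

Call the components of the closure of $X\setminus N$ *pieces*. Since $N$ is connected and $X\subset S^3$, each piece is irreducible and has connected boundary.

Let $E$ be a piece. No component of $P\cap E$ is a disk. Each curve of $P\cap\partial E$ misses $\Gamma$ and has a non-empty union of components of $\Gamma$ on each side in $\widehat P$. Such a curve bounds no disk in $P$, so it is non-trivial in $\pi_1X$. It also follows that $P\cap E$ is $\pi_1$-injective in $X$.

**Lemma 10.** *A piece disjoint from $P$ is a handlebody. No piece contains an incompressible torus.*

*Proof.* Cutting a piece along $P$ gives components of the manifold obtained by cutting $X$ along $P$ and then along the inner faces of $\Lambda$. These faces are disks, so by Lemma 3(b) the components are handlebodies. This proves the first claim.

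Suppose that $T$ is an incompressible torus in the interior of a piece $E$. Isotope it so that all curves of $T\cap P$ are essential on both $T$ and $P\cap E$. There is at least one such curve, since a handlebody contains no incompressible torus. This curve is non-trivial in $\pi_1X$, so $T$ lies in no ball in $X$.

The side of $T$ away from $\partial X$ lies in $E$, so it is not a solid torus. A compressible torus in an irreducible manifold lies in a ball or bounds a solid torus. Hence $T$ is incompressible in $X$, and therefore parallel to $\partial X$.

Then $N$ lies in a collar of $\partial X$, so the image of $\pi_1N$ in $\pi_1X$ is abelian. But $N$ contains a neighbourhood in $P$ of two boundary components and an edge joining them. Since $m\ge4$, this is a $\pi_1$-injective pair of pants, a contradiction. ∎

### The bound $t(K)\le3$

Suppose that $t(K)\ge4$. By Proposition 6, some piece $E$ is not a handlebody. By Lemma 10 it meets $P$. So $\Gamma$ has a non-disk face and is disconnected.

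By Lemma 10, every piece bounded by a sphere or a torus is a handlebody. Proposition 9 now shows that $\Sigma=\partial E$ has genus two and that all other pieces are handlebodies.

Moreover, $\Sigma$ is incompressible in $E$. Otherwise a compressing disk would cut $E$ into manifolds bounded by tori. These would be solid tori by Lemma 10, and $E$ would be a handlebody.

Let $X'$ be the closure of $X\setminus E$. It is the union of $N$ and handlebodies. Put $M'=X'(r)$, so that $M=M'\cup_\Sigma E$. By Lemma 7:

$(*)$ *The boundary of every component of $\widehat P\cap M'$ is null-homologous in $\Sigma$.*

**Step 1: $M'$ is irreducible.** If $\Sigma$ is incompressible in $X'$, this is Lemma 3(a).

Otherwise $\Sigma$ has a compressing disk in $X'$. After banding two parallel copies if necessary, the boundary of this disk separates $\Sigma$. Since $X'\subset S^3$, the disk then separates $X'$. So $X'=X''\natural J$, where $J\subset S^3$ is bounded by a torus and $\partial X''$ consists of $\partial X$ and a torus $T$.

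The region $U$ of $X$ on the other side of $T$ contains $E$. It therefore contains a curve that is non-trivial in $\pi_1X$, so $T$ lies in no ball in $X$. Hence either $U$ is a solid torus or $T$ is parallel to $\partial X$.

Suppose that $U$ is a solid torus. Fill $J$ with a solid torus $J'$ so as to obtain $S^3$. Attaching the handlebody $U\natural J'$ to $X''\natural J$ then gives $X\#S^3\cong X$. By Proposition 6, $t(K)\le3$, contrary to assumption.

So $X''$ is a collar of $\partial X$, and $M'=(S^1\times D^2)\natural J$ is irreducible.

**Step 2: compressing $\Sigma$.** Let $D\subset\widehat P$ be an innermost disk bounded by a curve $c$ of $\widehat P\cap\Sigma$. Since $P\cap E$ has no disk component, $D\subset M'$. The curve $c$ is essential on $\Sigma$, because it is non-trivial in $\pi_1X$. By $(*)$ it separates $\Sigma$.

Let $E_c$ be the union of $E$ and a thin neighbourhood of $D$, and let $M_c$ be the closure of $M\setminus E_c$. Their common boundary is a pair of tori. The manifold $M_c$ is $M'$ cut along a disk, so its components are irreducible.

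**Step 3: $E_c$ is irreducible and boundary-irreducible.** By Lemma 4(c), the disk $D$ contains equally many positive and negative vertices of $\Gamma$. So $D\cap X$ can be completed, by a 2-chain in $\partial X$, to a 2-chain $C\subset X'$ with boundary $c$.

The push-off of $c$ from $P$ misses $C$. Thus $P$ induces the zero framing on $c$. So does $\Sigma$, which is transverse to $P$ along $c$.

Let $W$ be the closure of $S^3\setminus E$, and let $W_c$ be $W$ with a 2-handle attached along $c$. Surgery with the framing induced by $\Sigma$ attaches a 2-handle along $c$ to each side of $\Sigma$. Hence zero surgery on $c$ is
$$S^3_0(c)=E_c\cup W_c .$$
By Lemma 3(c) and (G), this manifold is irreducible.

The chain $C$ and the core of the 2-handle of $W_c$ form a 2-cycle in $W_c$. This cycle meets the core of the surgery on $c$ algebraically once. So $W_c$ lies in no ball in $S^3_0(c)$.

Any sphere in the interior of $E_c$ bounds a ball in $S^3_0(c)$. The set $W_c$ is connected, misses the sphere, and does not lie in the ball. So the ball lies in $E_c$, and $E_c$ is irreducible. Being connected and bounded by two tori, it is also boundary-irreducible.

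**Step 4: every curve of $\widehat P\cap\Sigma$ is parallel to $c$ on $\Sigma$.** These curves are disjoint and essential on a surface of genus two. So the separating ones are parallel to $c$.

Suppose that some are non-separating. Choose one, $c'$, that bounds a disk in $\widehat P$ containing no other non-separating one. Cut this disk along $\Sigma$, and let $F$ be the component adjacent to $c'$. Its boundary consists of $c'$ and curves parallel to $c$, so it is not null-homologous in $\Sigma$. By $(*)$, $F\subset E$.

Since $F$ is planar and $c$ bounds a disk in $E_c$, the curve $c'$ is null-homotopic in $E_c$. But $c'$ is essential on $\partial E_c$. By the loop theorem, this contradicts Step 3.

**Step 5: the contradiction.** By Step 4, every curve of $\widehat P\cap\partial E_c$ bounds a disk in $\partial E_c$. Surgering $\widehat P$ along innermost such disks gives an essential sphere in $M$ that misses $\partial E_c$. This sphere lies in $E_c$ or in $M_c$, both of which are irreducible. This contradiction proves that $t(K)\le3$.

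### Completion of Theorem 1

Heegaard genus is additive under connected sum [Hk]. So if $g(M)\le2$, the reducible rational homology sphere $M$ is a sum of two lens spaces. Greene's theorem [Gr] then says that $K$ is a cable, which it is not. Therefore
$$3\le g(M)\le t(K)+1\le4 . \tag{3}$$
This proves Theorem 1. ∎

### Proof of Corollary 2

Part (1) follows from the inequalities (3).

For (2), the group of a counterexample has four generators, since $t(K)\le3$. After Nielsen transformations, one of them generates $H_1(X)$ and the other three are null-homologous. These three normally generate the commutator subgroup, so they generate the Alexander module. The first homology of the double branched cover is obtained from that module by setting the variable equal to $-1$, so it too has three generators.

For part (3), a cabling surgery is the sum of a lens space and a non-integral surgery on the companion. By [GL1] it has at most two prime summands. So a surgery with more summands is a counterexample, and the inequalities (3) apply.

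By [VS, Hw], $M=L_1\#L_2\#Y$, where the $L_i$ are lens spaces and $Y\ne S^3$ is a homology sphere. Then $g(Y)\ge2$ and $g(M)=2+g(Y)$. The inequalities force $g(Y)=2$ and $t(K)=3$. ∎
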